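\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\calclayout

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\one{\mathsf{1}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\CC{\mathcal{C}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\K{\mathcal{K}}
\def\T{\mathcal{T}}
\def\RR{\mathcal{R}}
\def\QQ{\mathcal{Q}}
\def\V{\mathbf{V}}
\def\eps{\varepsilon}
\def\sbs{\subseteq}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Mid}{Mid}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tw}{tw}

\begin{document}
\title[Mapping Class Groups and Hilbert Space]{Mapping Class Groups and Uniformly Lipschitz Actions on Hilbert Space}
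\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hyperbolic groups and mapping class groups are known to admit proper, uniformly Lipschitz affine actions on $\ell^1$. We prove that the mapping class group of every orientable surface of finite type admits such an action on Hilbert space. In particular, it acts properly by isometries on a uniformly convex Banach space. The action is assembled from uniformly bounded representations, with a common bound, whose coefficients vanish at infinity and tend pointwise to $1$. To cope with the failure of local finiteness of curve graphs, we show that their first-order definable relations can be decided by a bounded number of equality tests.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
An affine action of a countable group on a Banach space is \emph{uniformly Lipschitz} if its linear part $\pi$ satisfies $\sup_g\|\pi(g)\|<\infty$, and \emph{proper} if $\|g\cdot0\|\to\infty$ as $g\to\infty$. Gartland \cite{Gar} used Lipschitz free spaces to construct a proper, uniformly Lipschitz action on $\ell^1$ for every hyperbolic group, and Dru\c{t}u and Mackay \cite{DM} constructed one for every mapping class group. Both works were motivated by Shalom's conjecture, which asks for such actions of hyperbolic groups on Hilbert space.

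The two targets have turned out to be very different. Every finitely generated group with Property A, including $\mathrm{SL}_3(\Z)$, has a proper, uniformly Lipschitz action on $\ell^1$ \cite{GVZ}. On Hilbert space, lattices in $\mathrm{Sp}(n,1)$ have one \cite{Nis}, while every uniformly Lipschitz affine action of a lattice in a simple Lie group of higher rank has a fixed point \cite{Opp,dLdlS}. Hilbert space therefore separates rank one from higher rank. Mapping class groups share features with lattices of both kinds, and the purpose of this article is to show that they fall on the rank one side. This does not follow from acylindrical hyperbolicity, since some acylindrically hyperbolic groups have the fixed point property above \cite[\S2.1]{DM}.

\subsection{Main Results and Plan of the Proof}
Let $S$ be a connected orientable surface of finite type and $\Mod(S)$ its mapping class group.

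\begin{thm}[Theorem~\ref{thm:main}]\label{thm:A}
The group $\Mod(S)$ admits a proper, uniformly Lipschitz affine action on a Hilbert space. Consequently, it admits a proper isometric action on a uniformly convex and uniformly smooth Banach space.
\end{thm}

The Lipschitz constant depends on $S$. We estimate neither this constant nor the rate at which orbits escape. Theorem~\ref{thm:A} is deduced from the following statement about linear representations.

\begin{thm}[Theorem~\ref{thm:coefficients}]\label{thm:B}
There are a finite index subgroup $G\le\Mod(S)$, a constant $c$, Hilbert space representations $\pi_n$ of $G$, and vectors $v_n,w_n$ with the following properties. The norms $\|\pi_n(g)\|$, $\|v_n\|$, $\|w_n\|$ are all at most $c$, and the functions $g\mapsto\langle\pi_n(g)v_n,w_n\rangle$ vanish at infinity and converge pointwise to $1$.
\end{thm}

The first difficulty is that curve graphs are locally infinite. Call a relation $R\sbs A\times B$ \emph{blocky} if there are finitely many pairs of maps $u_j,v_j$, defined on $A$ and $B$ respectively, with
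\begin{equation}\label{eq:blocky}
\one_R(a,b)=\sum_{j=1}^r\pm\one[u_j(a)=v_j(b)].
\end{equation}
The next result is our substitute for local finiteness.

\begin{thm}[Theorem~\ref{thm:blocky}]\label{thm:C}
If $S$ has complexity at least $2$, then every relation between two tuples of curves that is first-order definable in the curve graph is blocky.
\end{thm}

We prove Theorem~\ref{thm:C} in \S\ref{s:local}, and in \S\ref{s:coordinates} we extract $\ell^2$-coordinates from blocky relations. In \S\ref{s:graphs} we construct finitely many hyperbolic graphs which together detect all non-annular subsurface projections. In \S\ref{s:routes} we join any two vertices $x,y$ of such a graph by a random path, generated by an automaton that forgets both endpoints exponentially fast. In \S\ref{s:hilbert} we show that the generating function of the length of this path is a coefficient of a uniformly bounded representation, with bounds that persist as its variable tends to $1$. Annular projections need a separate argument, since Dehn twists are central in curve stabilizers. They are treated by perturbation in \S\ref{s:twists}.

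\subsection{Earlier Work}
To our knowledge, no proper action of $\Mod(S)$ on any uniformly convex space was known in genus at least $3$. The closest results are the $\ell^1$-actions cited above, the actions of hyperbolic groups on $\ell^p$ for $p$ near $1$ due to Gartland and Zheng \cite{GZ}, and the actions with unbounded linear part that Lafforgue \cite{Laf} and Lajoinie-Dodel \cite{Laj} constructed for hyperbolic and relatively hyperbolic groups. Theorem~\ref{thm:B} is related to a question of Vergara \cite[Question~2]{Ver}.

Several ideas are borrowed. Analytic families with coefficients $z^{\text{length}}$ go back to Pytlik and Szwarc \cite{PS}; see also Ozawa \cite{Oza}. Comparing norms attached to different basepoints is the method of \cite{Laf}. Averaging along a flow toward a basepoint is due to Mineyev \cite{Min}, and Markov chains play a similar role in \cite{GZ}. The factorizations in Lemma~\ref{lem:multilinear} follow Pisier \cite{Pis}. Blocky matrices and equality tests are studied in \cite{HHH}. Theorem~\ref{thm:C} was suggested by the stability of the theory of the curve graph, proved by Disarlo, Koberda, and de la Nuez Gonz\'alez \cite{DKN}.

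\section{Preliminaries}
Throughout, ``bounded'' means bounded in terms of $S$ and of parameters already fixed, and $C$ denotes such a bound. Objects at bounded distance are \emph{near} each other. A \emph{bounded combination} is a linear combination with boundedly many terms and bounded coefficients. A family of functions or sets has \emph{bounded overlap} if boundedly many members are nonzero at, or contain, any given point.

\subsection{Coefficients of Uniformly Bounded Representations}
Let $G$ be a finitely generated group. Let $B_c(G)$ consist of the functions $g\mapsto\langle\pi(g)v,w\rangle$, where $\pi$ is a representation on a complex Hilbert space with $\sup_g\|\pi(g)\|\le c$. With the norm $\inf\|v\|\|w\|$ it is a Banach space. Its unit ball is closed under pointwise limits, as one sees by taking ultraproducts. Tensor products show that multiplication $B_c\times B_{c'}\to B_{cc'}$ is contractive.

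\begin{lemma}\label{lem:multilinear}
Suppose $N(g)$, $g\in G$, are operators of norm at most $c$, and that $\varphi(g_1\cdots g_d)=\langle N(g_1)\cdots N(g_d)v,w\rangle$ for all $d\ge0$ and $g_i\in G$. Then $\|\varphi\|_{B_c}\le\|v\|\|w\|$.
\end{lemma}

\begin{proof}
Let $H_1$ be the closed span of the vectors $N(g_1)\cdots N(g_d)v$. Let $H_2\sbs H_1$ be the common kernel of the functionals $\langle N(g_1)\cdots N(g_d)\,\cdot\,,w\rangle$. Both spaces are invariant, and $N(g)N(h)-N(gh)$ and $N(1)-I$ map $H_1$ into $H_2$. Hence $N$ induces a representation on $H_1/H_2$ with coefficient $\varphi$.
\end{proof}

\begin{lemma}\label{lem:proper}
If a bounded sequence in $B_c(G)$ consists of functions vanishing at infinity and tends pointwise to $1$, then $G$ has a proper, uniformly Lipschitz affine action on a Hilbert space.
\end{lemma}

\begin{proof}
Write the functions as $\varphi_n=\langle\pi_n(\cdot)v_n,w_n\rangle$ with bounded vectors, and let $(\pi,v)$ be an ultraproduct of the $(\pi_n,v_n)$. The invariant norm $\sup_g\|\pi(g)\,\cdot\,\|$ is uniformly convex, so the closed convex hull of $\pi(G)v$ contains a fixed vector. Thus, for each $k$, there are an $n=n(k)$ and a convex combination $u_k$ of translates of $v_n$ such that the generators of $G$ move $u_k$ by less than $2^{-k}$ and $|\langle u_k,w_n\rangle|>1/2$. Since $\langle\pi_n(g)u_k,w_n\rangle$ vanishes at infinity, $\|\pi_n(g)u_k-u_k\|\ge1/C$ outside a finite set. Therefore $\oplus_k(\pi_{n(k)}(g)u_k-u_k)$ is a proper cocycle for $\oplus_k\pi_{n(k)}$.
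\end{proof}

\subsection{Curves and Subsurface Projections}\label{ss:surfaces}
The mapping class group of a surface with boundary embeds in that of a larger punctured surface. For punctured surfaces of complexity at most $1$ it is virtually free, and Theorems~\ref{thm:A} and~\ref{thm:B} are classical. We therefore assume that $S$ has no boundary and has complexity $\xi=3\,\mathrm{genus}-3+\#\mathrm{punctures}\ge2$.

We follow \cite{MM1,MM2}. Subsurfaces are connected, essential, and not pairs of pants. They include $S$ and annuli. An annulus has complexity $0$, its boundary is understood to be its core, and it is disjoint from any subsurface in which it is peripheral. Two distinct subsurfaces are nested, are disjoint, or \emph{overlap}. Each subsurface $U$ has an unbounded hyperbolic curve graph $\CC(U)$. A curve $a$ \emph{cuts} $U$ if its projection $\pi_U(a)\sbs\CC(U)$ is nonempty. Sets of curves are projected by taking unions, and $d_U(a,b)=\diam(\pi_U(a)\cup\pi_U(b))$.

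A geodesic in $\CC(U)$ is \emph{tight} if its vertices lie in multicurves $m_i$, with each curve of $m_i$ at distance $|i-j|$ from each curve of $m_j$ for $i\neq j$, such that every curve of $U$ crossing an interior $m_i$ crosses $m_{i-1}$ or $m_{i+1}$. In complexity $1$, all geodesics count as tight. Any two curves are joined by a tight geodesic, and the $m_i$ that fail to cut a given subsurface are consecutive \cite[\S4]{MM2}.

By \cite[Proposition~5.8]{BBF}, the subsurfaces can be given finitely many colors so that distinct subsurfaces of the same color overlap, and so that a finite index subgroup $G$ preserves each color. We fix such a $G$ that is torsion-free. Let $G_U$ consist of the elements of $G$ supported in $U$. This group acts coboundedly on $\CC(U)$ and fixes every curve not cutting $U$. Fix a tuple $\mu$ of curves that fills $S$ and contains a curve of each topological type. We identify $g\in G$ with $g\mu$.

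There is a constant $M$ for which the following standard facts hold. Here $a,b$ are curves or translates of $\mu$ that cut the subsurfaces in question.
\begin{enumerate}[(P1)]
\item Two curves that meet at most twice, or belong to one translate of $\mu$, satisfy $d_U\le M$. If $U,V$ are disjoint and $\xi(V)\ge\xi(U)$, then mapping classes supported in $U$ move each point of $\CC(V)$ by at most $M$.
\item If $U,V$ overlap and $d_U(a,\partial V)>M$, then $a$ cuts $V$ and $d_V(a,\partial U)\le M$ \cite{Beh}.
\item If $U\subsetneq V$, a geodesic of $\CC(V)$ whose vertices all cut $U$ has projection of diameter at most $M$ \cite[Theorem~3.1]{MM2}. Also, $d_U(a,b)>M$ implies $d_V(a,\partial U)+d_V(\partial U,b)\le d_V(a,b)+M$.
\item Given $D$, boundedly many $U$ satisfy both $d_U(a,b)>M$ and $d_V(a,\partial U)\le D$ for all $V\supsetneq U$.
\item Given $D$, only finitely many $a$ satisfy $d_U(\mu,a)\le D$ for all $U$ \cite[Theorem~6.12]{MM2}.
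\item Given $R$, each $\CC(U)$ has a cover by sets of bounded diameter such that every $R$-ball meets boundedly many of them \cite{BF}.
\item For every $r$ there is a $\lambda$ with the following property. If $U$ is not an annulus and $a,b\in\CC(U)$, then the number of vertices at distance at least $\lambda$ from $a$ and $b$ on tight geodesics from $B(a,r)$ to $B(b,r)$ is bounded in terms of $r$ and $d_U(a,b)$ (\cite[Theorem~1.2]{Bow}, see also \cite{Web}).
\end{enumerate}
Fact (P4) is the large link argument of \cite{MM2}. By (P3), one of the first $D+C$ vertices of a geodesic from $a$ to $b$ fails to cut $U$. This confines $U$ to boundedly many proper subsurfaces, in which one repeats the argument. In complexity $1$, fact (P7) is elementary, because the endpoints of any edge separate the Farey graph.

\section{Local Relations and Equality Tests}\label{s:local}
In this section we introduce a class of relations that contains the first-order definable ones, and we prove that its members are blocky.

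\begin{definition}
A \emph{$K$-rotation} of a tuple of curves $(x_i)$ is a tuple $(h_ix_i)$, where the $h_i$ lie in a single group $G_U$ and
\[
d_U(x_i,x_j)>K\quad\text{and}\quad d_U(h_ix_i,h_jx_j)>K
\]
whenever $x_i,x_j$ cut $U$ and $h_i\ne h_j$. A relation on tuples of curves is \emph{local} if, for some $K$, it is invariant under $K$-rotations. A function is local if it takes finitely many values and its level sets are local. We allow additional variables that range over finite sets.
\end{definition}

Taking $U=S$ shows that local relations are $G$-invariant. If the curves cutting $U$ all receive the same $h$, then the rotation applies $h$ to the whole tuple. Hence a $G$-invariant relation is local whenever the curves in each of its tuples have uniformly bounded pairwise projections. Examples are equality, having a given intersection number, and belonging to $G\mu$.

\begin{lemma}\label{lem:quantifiers}
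Local relations are closed under Boolean operations and under quantification over curves.
\end{lemma}

\begin{proof}
Only $\exists$ needs an argument. Let $R(x_0,x_1,\dots,x_n)$ hold, with $R$ invariant under $K$-rotations. It suffices to extend any $2K$-rotation of $(x_1,\dots,x_n)$ to a $K$-rotation. If $x_0$ does not cut $U$, take $h_0=1$. If $d_U(x_0,x_i)\le K$ for some $i$, take $h_0=h_i$. Otherwise choose $h_0$ so that $h_0x_0$ is far from every $h_ix_i$ in $\CC(U)$.
\end{proof}

We code a non-annular subsurface by two curves that fill it. Its color is a local function of the code. Indeed, if the two curves are far apart in $\CC(U)$ before and after a rotation, then curves missing both of them miss $U$, so the filled subsurface does not change. By Lemma~\ref{lem:quantifiers}, we may now quantify over non-annular subsurfaces and refer to their colors, inclusions, curves, and (tight) geodesics of bounded length. We may also count up to a fixed bound. We use these operations without further comment.

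\begin{lemma}\label{lem:rotation}
Let $h\in G_U$, and let $x$ be a curve with $d_U(\mu,x),d_U(\mu,hx)>2M$. Among subsurfaces $V\neq U$ with $\xi(V)\ge\xi(U)$, there is a complexity-preserving injection from those with $d_V(\mu,hx)>D+2M$ to those with $d_V(\mu,x)>D$.
\end{lemma}

\begin{proof}
If $V\supsetneq U$, then $d_V(\partial U,hx)=d_V(\partial U,x)$, so (P3) gives $d_V(\mu,hx)\le d_V(\mu,x)+M$. The same inequality holds by (P1) if $V$ is disjoint from $U$. In these cases send $V$ to itself.

Suppose $V$ overlaps $U$. By (P2), either $d_U(\mu,\partial V)\le M$ or $d_U(hx,\partial V)\le M$. In the first case, (P2) places both $x$ and $hx$ within $M$ of $\partial U$ in $\CC(V)$, and we send $V$ to itself. In the second case we send $V$ to $V'=h^{-1}V$. Then $d_U(x,\partial V')\le M$, so (P2) places $\mu$ within $M$ of $\partial U$ in both $\CC(V)$ and $\CC(V')$. Since $d_V(hx,\partial U)=d_{V'}(x,\partial U)$, we get $d_{V'}(\mu,x)>D$. The images in the two cases have different projections to $\CC(U)$, so the map is injective.
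\end{proof}

\begin{theorem}\label{thm:blocky}
A local relation is blocky, for every division of its variables into two tuples.
\end{theorem}

\begin{proof}
Give the two tuples to two players. In a \emph{test}, each player names an object, depending on their own input and on earlier outcomes, and both learn whether the two objects are equal. Announcing a bit is a test. The indicator of a sequence of outcomes is a product of equalities and their negations, and expanding it gives an expression \eqref{eq:blocky}. It therefore suffices to decide the relation with boundedly many tests.

Let $x_1,\dots,x_n$ be the curves and $K$ the rotation constant. Call $(i,U)$ \emph{$D$-large} if $x_i$ cuts $U$ and $d_U(\mu,x_i)>D$. Let $P(j,m)$ be the following statement: for every $D$, boundedly many tests suffice on the inputs that have no $D$-large pair of complexity above $j$ and at most $m$ of complexity $j$. By (P5), $P(0,0)$ holds. By (P3) and (P4), $P(j+1,0)$ follows from the statements $P(j,m)$, $m\geq0$. The theorem is $P(\xi,n)$. It remains to deduce $P(j,m)$ from $P(j,m-1)$.

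The players announce how many large pairs of complexity $j$ they hold. We may assume that the first player holds one, with subsurface $U$. They test whether $U$ occurs in a large pair of the second player. If it does, both know $U$, and all curves cutting $U$ take part in the next step. Otherwise only the first player's curves cutting $U$ take part, and the second player's curves cutting $U$ project within $D$ of $\mu$.

Put $R=D+K+2M$ and take the cover of $\CC(U)$ from (P6). Choose a vertex in the projection of each participating curve, and give the first player an extra vertex in $\pi_U(\mu)$. For each chosen vertex, list the members of the cover that meet its $R$-ball. The players test which lists intersect. This divides the vertices into connected classes of bounded diameter, at distance more than $R$ from each other. Each class has a member of the cover near it that is known to all players with a vertex in that class.

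Number the classes not containing $\mu$ by $l=1,2,\dots$. Using a rule fixed in advance, choose an element of $G_U$ that moves the known member for class $l$ to distance $lR'+O(1)$ from $\pi_U(\mu)$. Here $R'$ is a large constant. Apply this element to the curves of that class, and leave all other curves alone. This is a $K$-rotation, and each player can compute their own new curves. The new projections to $\CC(U)$ are near $\mu$. By Lemma~\ref{lem:rotation}, for a bounded $D'$, the new input has no $D'$-large pair of complexity above $j$ and at most $m-1$ of complexity $j$.
\end{proof}

\section{Coordinates for Blocky Families}\label{s:coordinates}
This section is combinatorial. A family $\F$ of subsets of a set $Y$ is \emph{blocky} if the relation $y\in F$ is. By \eqref{eq:blocky}, there are then functions $v_c:Y\to\{0,\pm1\}$, at most $r$ of them nonzero at each point, such that each $\one_F$ equals $v_t:=\sum_{c\in t}v_c$ for a set $t$ of at most $r$ indices. A \emph{sunflower} is a family of sets whose pairwise intersections all equal one set, its \emph{kernel}. The parts outside the kernel are its \emph{petals}. Every sufficiently large family of sets of size at most $r$ contains a sunflower of any prescribed size \cite{ER}.

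\begin{lemma}\label{lem:mobius}
Let $\T$ be a family of sets of at most $r$ indices, and let $N\ge1$. Let $\T'$ consist of the sets $\kappa$ such that, for every set $Z$ of at most $N$ indices, some $t\in\T$ satisfies $t\supsetneq\kappa$ and $(t\setminus\kappa)\cap Z=\emptyset$. Define $e_t$, for $t\in\T\cup\T'$, by
\[
v_t=e_t+\sum_{\kappa\in\T',\ \kappa\subsetneq t}e_\kappa.
\]
Then the functions $e_t$ have overlap bounded in terms of $r$ and $N$.
\end{lemma}

\begin{proof}
Fix $y$. We bound the number of $t$ of size $j$ with $e_t(y)\ne0$ by induction on $j$. Let $Z_0$ be the union of $\{c:v_c(y)\neq0\}$ and all such $t$ of smaller size. If there are too many of size $j$, they contain a sunflower with more than $N+|Z_0|$ petals. Any set of $N$ indices misses one of the petals, so the kernel $\kappa$ lies in $\T'$. Choose a member $t$ whose petal misses $Z_0$. Then $v_t(y)=v_\kappa(y)$, and every $\kappa'\subsetneq t$ with $e_{\kappa'}(y)\ne0$ lies in $\kappa$. The defining formulas for $t$ and $\kappa$ give $e_t(y)=0$, a contradiction.
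\end{proof}

If $N\ge nr$, a greedy choice shows that each $\kappa\in\T'$ is the kernel of a sunflower $t_1,\dots,t_n$ in $\T$. It follows that
\begin{equation}\label{eq:majority}
\text{at each point, all but at most $r$ of the functions $v_{t_i}$ agree with $v_\kappa$.}
\end{equation}

A set is \emph{$(\F,n)$-simple} if it is built from $n$ members of $\F$ by unions, intersections, and differences. We say \emph{$\F$-simple} when $n$ is bounded. If $\F$ is blocky, so is the family of $(\F,n)$-simple sets.

\begin{lemma}\label{lem:coordinates}
For a blocky family $\F$ there is a family $\E$ of bounded overlap, called \emph{coordinates} for $\F$, with the following properties. Each $E\in\E$ is $\F$-simple and lies in a member of $\F$. The indicator of each $(\F,n)$-simple set is a bounded combination of the $\one_E$, with bounds depending only on $n$ and $r$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:mobius} to index sets representing $\F$, with $N=(2r+1)r$. By \eqref{eq:majority}, each $v_\kappa$ is the majority vote of $2r+1$ members of $\F$. Each $e_t$ is therefore constant on the atoms of boundedly many members of $\F$ and vanishes outside their union. Let $\E_0$ consist of the atoms on which $e_t\neq0$, for all $t$. This family has bounded overlap, and each member of $\F$ is $\E_0$-simple. Let $\E$ be the family of nonempty intersections of members of $\E_0$, and use inclusion--exclusion.
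\end{proof}

Note that the complexity of the members of $\E$ does not depend on $n$.

A linear combination is \emph{reduced} if no nonempty subsum vanishes. Any combination can be reduced by deleting terms. If the members of $\F$ have bounded diameter in a metric space, then a reduced bounded expression for $\one_F$ uses only coordinates near $F$. The next lemma turns row bounds on a matrix into column bounds.

\begin{lemma}\label{lem:congestion}
Let $\varphi_i=\sum_{j\in J_i}c_{ij}e_j$ be reduced combinations of functions, with $|J_i|\le r$, and suppose that all the $J_i$ share an index. If at most $r$ of the $\varphi_i$ and at most $r$ of the $e_j$ are nonzero at each point, then the number of indices $i$ is bounded in terms of $r$.
\end{lemma}

\begin{proof}
Otherwise, more than $2r^2$ of the $J_i$ form a sunflower, possibly with empty petals, whose kernel $\kappa$ is nonempty. Choose at most $r$ points such that the only function in the span of $\{e_j\}_{j\in\kappa}$ vanishing at all of them is $0$. For some member $J_i$ of the sunflower, both $\varphi_i$ and all $e_j$ with $j\in J_i\setminus\kappa$ vanish at these points. Then $\sum_{j\in\kappa}c_{ij}e_j=0$, a contradiction.
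\end{proof}

\section{Hyperbolic Graphs with Finite Sets of Midpoints}\label{s:graphs}
Fix a color of non-annular subsurfaces, and let $\V$ be the set of subsurfaces containing a non-annular subsurface of that color. No two members of $\V$ are disjoint. The finitely many families $\V$ together contain all non-annular subsurfaces. The goal of this section is the following theorem.

\begin{theorem}\label{thm:graph}
There is a connected $G$-graph $X$, whose vertices are tuples of curves and include $G\mu$, with local vertex set and local adjacency relation. There are also constants $\delta,\ell$ and a local relation $v\in\Mid(a,b)$, defined when $d(a,b)=\ell$, such that:
\begin{enumerate}[(1)]
\item $X$ is $\delta$-hyperbolic, and $d_V(x,y)\le Cd(x,y)+C$ for $x,y\in G\mu$ and $V\in\V$;
\item $\Mid(a,b)$ is a nonempty set of vertices within $\delta$ of every geodesic $[a,b]$;
\item for all $a,b$, the union of the sets $\Mid(a',b')$ with $a'\in B(a,100\delta)$ and $b'\in B(b,100\delta)$ has bounded cardinality.
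\end{enumerate}
\end{theorem}

Subsurface projections need not be local, so we first approximate them by local relations. The error must be independent of the parameters.

\begin{lemma}\label{lem:Pi}
For every $D$ there is a local relation $\Pi(V,a,c)$, for non-annular $V$, curves $a$ cutting $V$, and $c\in\CC(V)$, that implies $d_V(a,c)\le\xi M$. If $d_{V'}(a,\partial V)\le D$ for all $V'\supsetneq V$, then it holds for some $c$.
\end{lemma}

\begin{proof}
Let $\Pi(V,a,c)$ say that $a$ is joined to $c$ by at most $\xi$ geodesics of length at most $D+\xi M$, each in the curve graph of some $V'\supsetneq V$, whose vertices all cut $V$. The first claim is (P3). For the second, start with $V_0=S$ and $a_0=a$. While $V_i\ne V$, follow a geodesic in $\CC(V_i)$ from $a_i$ to $\partial V$. Let $b$ be its first vertex not cutting $V$, and let $a_{i+1}$ be the preceding one. Then $a_{i+1}$ and $V$ lie in one component $V_{i+1}$ of $V_i\setminus b$. By (P3), $d_{V_{i+1}}(a,a_{i+1})\le\xi M$, which gives the bound on the lengths.
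\end{proof}

Consider tuples $x$ of curves, of bounded length, such that every $V\in\V$ is cut by an entry. Let $x_V$ be the first such entry. In this section, $d_V(x,y)$ means $d_V(x_V,y_V)$. The \emph{width} of $x$ is the supremum, over $V\in\V$, of the distances $d_V$ between entries cutting $V$.

\begin{lemma}\label{lem:close}
Let $M_0\ge M$ and $M_1=M_0+4\xi M$. For every $w$ there is a local relation, \emph{closeness}, with the following property for tuples of width at most $w$. If $d_V(x,y)\le M_0$ for all $V\in\V$, then $x,y$ are close. If they are close, then $d_V(x,y)\le M_1$ for all $V\in\V$.
\end{lemma}

\begin{proof}
Take $D=M_1+2w+M$. Call $x,y$ close unless there are $V\in\V$ and $c,c'$ with $\Pi(V,x_V,c)$, $\Pi(V,y_V,c')$, and $d_V(c,c')>M_0+2\xi M$. The first claim is immediate. For the second, suppose that $V$ is maximal with $d_V(x,y)>M_1$. By (P3), both $x_V$ and $y_V$ are within $D$ of $\partial V$ in every larger subsurface. So $c,c'$ exist, and $x,y$ are not close.
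\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Coning off in $G$ the factors belonging to subsurfaces outside $\V$ gives a hierarchically hyperbolic space whose unbounded coordinates are indexed by $\V$ \cite[Proposition~2.4]{BHS1}. It is hyperbolic, since no two of them are orthogonal \cite[Corollary~2.16]{BHS3}. We use two properties of such spaces \cite{BHS2}. First, the distance between two points is bounded if and only if $\sup_{V\in\V}d_V$ is. Second, any two points are joined by a uniform quasi-geodesic whose projections stay near geodesics. By considering the center of a triangle, one obtains:
\begin{equation}\label{eq:between}
\text{if $\pi_V(v)$ is near $[\pi_V(a),\pi_V(b)]$ for all $V\in\V$, then $v$ is near $[a,b]$.}
\end{equation}

Choose $M_0$ to exceed the distances $d_V$ across edges of the coned-off space. Choose it also so that each tuple of length at most $\xi+2$ is within $M_0$ of some $g\mu$ in all $\CC(V)$, $V\in\V$. This is possible because one can project a marking successively, starting from the last entry, to the product regions of the entries \cite{BM}. Let $X_0$ be the graph on $G\mu$ in which close tuples are adjacent. It is quasi-isometric to the coned-off space.

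Let $K$ and $\ell_0$ be large. For $a,b\in X_0$ at distance at most $\ell_0$, define $\Mid_0(a,b)$ to consist of the tuples $(\partial V,c,c')$ obtained as follows. Take $V\in\V$ and curves $c_a,c_b$ with $\Pi(V,a_V,c_a)$ and $\Pi(V,b_V,c_b)$, where $D$ is large compared with $\ell_0$. Let $c,c'$ be at distance $3$ on a tight geodesic from $c_a$ to $c_b$, and at distance at least $K$ from its ends. Such a tuple cuts every $V'\in\V$, since $c,c'$ fill $V$ and $V'$ is not disjoint from $V$. The relation $\Mid_0$ is local. By (P3) and Lemma~\ref{lem:Pi}, $\Mid_0(a,b)$ is nonempty if some $d_V(a,b)$ is at least $3K$.

We claim that each such tuple projects near $[\pi_{V'}(a),\pi_{V'}(b)]$ for all $V'\in\V$, with a bound independent of $K$ and $\ell_0$. This is clear for $V'=V$. It follows from (P2) or (P3) if $\partial V$ cuts $V'$. If $V'\subsetneq V$, extend the tight geodesic by short geodesics to $\pi_V(a)$ and $\pi_V(b)$. By tightness and the size of $K$, an entry $c$ or $c'$ that cuts $V'$ is joined to one end of the extended path through multicurves that all cut $V'$. Now apply (P3). The same argument bounds the width of the tuple in terms of $\ell_0$.

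Form $X$ by adding all these tuples to $X_0$, joining each to the vertices of $X_0$ close to it. The quasi-isometry constants of $X_0\sbs X$ do not depend on $K$ or $\ell_0$. Let $\Mid(a,b)$ be the union of the $\Mid_0(a',b')$ with $a',b'\in X_0$ within distance $1$ of $a,b$. By \eqref{eq:between}, there is a $\delta$, independent of $K$ and $\ell_0$, for which (1) and the distance bound in (2) hold. We take $\delta$ large enough to serve in all the usual formulations of hyperbolicity.

Moving $a,b$ by $100\delta+1$ moves the possible curves $c_a,c_b$ within balls of some radius $r$ independent of $K$. Choose $K$ large compared with $r$ and with $\lambda$ from (P7). Choose $\ell$ so that distance at least $\ell-2$ forces some $d_V\ge3K$. Finally choose $\ell_0$ large compared with $\ell$. Then $\Mid(a,b)$ is nonempty. In (3), boundedly many $V$ occur by (P3) and (P4), and for each of them boundedly many $c,c'$ occur by (P7).
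\end{proof}

\section{Random Routes and Automata}\label{s:routes}
Fix a graph $X$ from Theorem~\ref{thm:graph}. In this section we construct a random path between any two vertices, and then describe its law by an automaton.

\subsection{Routes in a Random Environment}
Let $Z_r(a,b)$ be the union of the sets $\Mid(a',b')$ with $a',b'$ within $r$ of a geodesic from $a$ to $b$. For $r\le50\delta$, this set lies within $r+5\delta$ of $[a,b]$ and has boundedly many points in each ball of fixed radius. Put $L=10^4(\ell+\delta)$. Thinness of quadrilaterals gives the following rule, which we use repeatedly.
\begin{enumerate}
\item[(Z)] Let $a,b$ lie within $100\delta$ of $[x,y]$, and let $u$ lie between them along $[x,y]$, at distance at least $L/2$ from both. Then $u\in Z_r(a,b)$ implies $u\in Z_{r+5\delta}(x,y)$, and $u\in Z_r(x,y)$ implies $u\in Z_{r+5\delta}(a,b)$. The distance condition is unnecessary at $a$ if $a=x$, and at $b$ if $b=y$.
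\end{enumerate}

A \emph{route} from $x$ to $y$ is a sequence $x=v_0,\dots,v_n=y$, $n\geq1$, with $v_i\in Z_{15\delta}(v_{i-1},v_{i+1})$ for $0<i<n$. Its steps must have length at most $4L$, and at least $L$ unless $n=1$. By the local-to-global principle, routes are uniform quasi-geodesics whose vertices lie in order within $30\delta$ of $[x,y]$. By (Z), their interior vertices lie in $Z_{20\delta}(x,y)$.

Declare each vertex of $X$ \emph{active} independently with probability $1/2$, and call the result the \emph{environment} $\omega$. A vertex $u$ is \emph{compulsory} for $(a,b)$ if $u\in Z_{5\delta}(a,b)$, if $u$ is at distance at least $2L$ from $a$ and $b$, and if $u$ is the only active vertex of $Z_{15\delta}(a,b)\cap B(u,1.2L)$. A route is \emph{open} if, whenever $0<j-i\le10$, each vertex compulsory for $(v_i,v_j)$ is among $v_i,\dots,v_j$.

\begin{lemma}\label{lem:open}
In every environment, any two vertices $x,y$ are joined by an open route.
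\end{lemma}

\begin{proof}
Choose a maximal set of active vertices of $Z_{10\delta}(x,y)$ at distance at least $1.1L$ from each other and from $x,y$. Order it along $[x,y]$, and subdivide gaps longer than $4L$ using vertices of $Z_0(x,y)$. By (Z), this gives a route. A compulsory vertex lies in $Z_{10\delta}(x,y)$, and no other active vertex of this set is within $1.1L$ of it. By maximality it was chosen.
\end{proof}

The \emph{random route} from $x$ to $y$ is chosen backward from $y$. At each stage, we pick the preceding vertex uniformly among those for which the sequence is still the end of an open route from $x$.

\subsection{The Automaton}
Given a route, put $v_j=x$ for $j<0$ and $v_j=y$ for $j>n$, and let
\[
S_i=\bigl(Z_{30\delta}(v_{i-200},v_{i+200})\cup\{x,y\}\bigr)\cap B(v_i,100L).
\]
This set has bounded size, and it contains $Z_{25\delta}(x,y)\cap B(v_i,100L)$. Let $D_i$ record which vertices of $S_i$ are active, and which sequences of at most $11$ vertices of $S_i$ are ends of open routes starting at $x$.

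Being an open route is a condition on $11$ consecutive vertices. By (Z), a route from $x$ to a vertex of $S_i$ has its interior vertices in $Z_{20\delta}(x,y)$, and its openness depends only on the activity of vertices of that set lying before its end. Consequently, the list of sequences in $D_i$ is computed by a bounded recursion from $D_{i-500},\dots,D_{i-1}$ and the activity on $S_i$.

Define the \emph{state}
\[
s_i=(v_{i-1000},\dots,v_{i+200};\ D_{i-500},\dots,D_i),
\]
\emph{located} at $v_i$. Records $D_j$ with $j<0$ are omitted, and the state notes whether the first or last vertex of the route is among its entries. A \emph{transition} from $s_{i-1}$ to $s_i$ prolongs the route by one vertex, unless it is declared finished. It then chooses the activity of the vertices of $S_i$ not seen before, and computes $D_i$. Let $N_i$ be the number of $v$ for which $(v,v_{i+1},\dots,v_{\min(i+10,n)})$ is listed in $D_i$, with $N_n=1$. The \emph{weight} of the transition is
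\[
A(s_{i-1},s_i)=2^{-|S_i\setminus\bigcup_{j<i}S_j|}\,N_i^{-1}
\]
if $i=n$ or $v_i$ is one of these vertices $v$, and $0$ otherwise. We add an \emph{initial} state $x^-$ located at $x$, whose transitions choose $s_0$ in the same way. We also add a \emph{terminal} state $y^+$ located at $y$, reached from $s_n$ with weight $1$.

A \emph{path} is a sequence of transitions of positive weight, and its weight is their product. Let $\Sigma_1$ be the set of states reachable from initial states. Let $W(s,t)$ be the total weight of the paths from $s$ to $t$. Distances and Gromov products of states refer to their locations.

\begin{lemma}\label{lem:meeting}
We have $W(x^-,y^+)=1$ for all $x,y$, and $W(s,t)\le1$ on $\Sigma_1$. There is a $\theta<1$ with the following property. If $s'$ is near $s$ and $t'$ is near $t$, then the pairs of paths $s\to t$, $s'\to t'$ with no common state have total weight at most $C\theta^{d(s,t)}$.
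\end{lemma}

\begin{proof}
The paths from $x^-$ to $y^+$ describe the law of the random route, which proves the first claim. Next, fix a path from an initial state $x^-$ to $s$, and condition $\omega$ on the activities recorded along it. Then $W(s,t)$ is the expected sum of $\prod N_i^{-1}$ over the paths from $s$ to $t$ compatible with $\omega$. For fixed $\omega$, these products are probabilities of disjoint events for the backward choice starting from $t$. Their sum is therefore at most $1$.

For the last claim, use two independent conditioned environments. Along $[s,t]$, away from its ends, choose at least $d(s,t)/C-C$ well separated segments $J$ of length $10^4L$. Along each $J$, fix vertices $u_1,u_2,\dots\in Z_0(s,t)$ with consecutive distances in $[1.4L,1.6L]$. Let $F_J$ be the event that, in both environments, the $u_k$ are exactly the active vertices of $Z_{40\delta}(s,t)$ within $200L$ of $J$. These events are independent, are unaffected by the conditioning, and have probability at least $1/C$.

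Suppose $F_J$ occurs. By (Z), each $u_k$ is compulsory for a pair of vertices of any open route that runs past it, and there is no room for a vertex between $u_k$ and $u_{k+1}$. So both routes follow the $u_k$. Near the middle of $J$, their records $D_i$ agree as well. Indeed, a sequence there ends an open route from the initial vertex if and only if it ends an open route beginning $u_1,\dots,u_{11}$. Thus the two paths share a state. The weight in question is at most the probability that no $F_J$ occurs.
\end{proof}

\subsection{Comparing Adjacent Initial States}
Give each transition in $\Sigma_1$ an extra factor $z\in\C$. Let $f_s(y)$ be the resulting total weight of paths from $s$ to $y^+$, and put
\[
\psi_z(x,y)=f_{x^-}(y)=\sum_nz^nA^n(x^-,y^+).
\]
Then $\psi_1=1$, and $|\psi_z(x,y)|\le|z|^{d(x,y)/4L}$ for $|z|\le1$.

Let $N(s,t;s',t')$ be the total weight of the disjoint pairs of paths $s\to t$, $s'\to t'$. Exchanging the tails of two paths at their first common state \cite{Lin} gives
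\begin{equation}\label{eq:switch}
W(s,t)W(s',t')-W(s',t)W(s,t')=N(s,t;s',t')-N(s',t;s,t').
\end{equation}
Write $t^+$ for the terminal state at the location of $t$. The identity $z^n=1-(1-z)\sum_{j<n}z^j$ gives $\psi_z(x,\cdot)=1-(1-z)\sum_tW(x^-,t)f_t$, where $t$ ranges over non-initial states. For adjacent $x,x'$, apply \eqref{eq:switch} with $t'=t^+$ to obtain
\begin{equation}\label{eq:difference}
\psi_z(x',\cdot)-\psi_z(x,\cdot)=(1-z)(f_{(x,x')}-f_{(x',x)}),
\end{equation}
where $f_{(x,x')}=\sum_tN(x^-,t;x'^-,t^+)f_t$.

We enlarge the automaton so that $(x,x')$ is a state and $f_{(x,x')}$ has its usual meaning. The paths $\gamma:x^-\to t$ and $\gamma':x'^-\to t^+$ are within some fixed Hausdorff distance $c_0$. Read $\gamma$ one step at a time. After each step, read the shortest further portion of $\gamma'$ that makes it pass within $c_0$ of every state of $\gamma$ read so far. These portions have bounded length, and the current ends of the two paths stay near each other. We impose both bounds as conditions on transitions. Since the paths are quasi-geodesics, this rule and their disjointness can be checked by remembering boundedly many recent states of each.

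Let $\Sigma_2$ be the set of such memories reachable from the pairs $(x,x')$, each located at the current end of $\gamma$. A transition has the product of the weights read, with no factor $z$. A final transition reads the last step of $\gamma$, sums over the completions of $\gamma'$ to $t^+$, and moves to $t\in\Sigma_1$. Put $\Sigma=\Sigma_1\sqcup\Sigma_2$. We write $A_z$ for its weights including the factors $z$, and extend the notation $W$ and $f_s$ to $\Sigma$.

For a state $s$, let $O_s$ and $I_s$ be the sets of states reachable from $s$ and leading to $s$, respectively. For a vertex $a$ and a large constant $r$, define
\begin{align*}
O_a&=\{t:\text{some path $s\to t$ has }(s|a)_t\ge r\},\\
I_a&=\{t:\text{some path $t\to t'\to u$ has }(u|a)_{t'}\ge r\},
\end{align*}
where $t'=t$ is allowed. These are the states that can point away from $a$ and toward $a$. The set $I_a$ is closed under taking predecessors.

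\begin{lemma}\label{lem:automaton}
The automaton $\Sigma$ is $G$-invariant, and the following hold for a suitable $r$.
\begin{enumerate}[(1)]
\item Paths are uniform quasi-geodesics in $X$.
\item If $a,b$ are vertices or states, then $O_a\cap I_b$ lies near $[a,b]$ and has boundedly many members in each ball of fixed radius.
\item States are coded by tuples of curves, and their location and equality are local in the codes. For each of the finitely many positive weights, there is a local relation that links a code of a state exactly to the codes of its successors with that weight.
\item $W$ is bounded, and $W(s,t)\le C\theta^{d(s,t)}$ for $s,t\in\Sigma_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) holds because paths follow routes. Statement (3) follows from the construction and Lemma~\ref{lem:quantifiers}. The first part of (2) follows from (1) and hyperbolicity.

Consider $t\in\Sigma_1\cap O_a\cap I_b$. If $a$ is a state, let $a_0$ be the first vertex of the route that it records; otherwise let $a_0=a$. Define $b_0$ similarly, using the last vertex. For large $r$, (Z) shows that the route vertices recorded by $t$ lie in $Z_{20\delta}(a_0,b_0)\cup\{a_0,b_0\}$. They determine $t$ up to boundedly many choices. This proves (2) for $\Sigma_1$.

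For $t\in\Sigma_2$, increase $r$ and apply this result to each remembered state of $\gamma$ and $\gamma'$. The two paths stay near each other, so the only new case is that $\gamma'$ ends near $t$. Its last state is then determined by a nearby state of $\gamma$, for which there are boundedly many choices. We apply the result for $\Sigma_1$ with that terminal state in place of $b$.

The second part of (4) is Lemma~\ref{lem:meeting}. For the first part, sum over the last state of the path in $\Sigma_2$, using (2).
\end{proof}

\section{Uniformly Bounded Representations}\label{s:hilbert}
The main result of this section is Theorem~\ref{thm:family}, which realizes $\psi_z$ as a coefficient with bounds independent of $z$. We attach a Hilbert space of functions on $X$ to a basepoint $p$, and show that translating it changes the norm by a bounded factor.

\subsection{A Spanning Family at a Basepoint}
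\begin{lemma}\label{lem:frame}
Let $p\in X$ and $|z|\le1$. There is a uniformly bounded family $\Phi$ of functions on $X$, each with a location in $X$, that has the following properties. All bounds are independent of $z$.
\begin{enumerate}[(1)]
\item The members of $\Phi$ that are nonzero at $y$ are located near $[p,y]$, with boundedly many in each ball of fixed radius.
\item For each non-terminal $s$, the function $f_s-\sum_{t\in I_p}A_z(s,t)f_t$ is a bounded combination of members of $\Phi$ near $s$.
\item Let $g\in G$. Each $\varphi\in g\Phi$ is the sum of $\sum_{t\in E_\varphi}f_t$ and a bounded combination of members of $\Phi$. Each member of $\Phi$ is used for boundedly many $\varphi$. The sets $E_\varphi\sbs O_{gp}\cap I_p$ have bounded size and bounded overlap.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $z$ as an indeterminate when forming level sets, and consider only nonzero levels. Write $f_E=\sum_{t\in E}f_t$. Fix $\rho$ much larger than $r$, $\delta$, $L$, and the distance bound in Lemma~\ref{lem:automaton}(2). A \emph{ball} is the set $B(w)$ of states within $\rho$ of a vertex $w$. Choose $h$ so that paths of length at least $h$ cover distance at least $10\rho$. Let $\Sigma^j(t)$ be the set of ends of paths of length $j$ from $t$.

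\emph{Step 1: the invariant families.} Let $\F$ consist of the balls, the singletons, and the level sets of the functions $A_z(t,\cdot)$ and $A_z^h(t,\cdot)$. A \emph{source} is an $(\F,C_1)$-simple subset of some $B(w)\cap\Sigma^j(t)$, $j\in\{1,h\}$. Here $C_1$ is a constant specified below. A \emph{tail}, with \emph{center} $w$, is a level set of $\one_FA_z^{2h}$ for such a source $F$. Let $\T$ consist of the tails and the balls. Let $\mathcal L$ consist of the level sets of the functions $y\mapsto(\one_FA_z^i)(y^+)$, for sources $F$ and $0\le i<2h$.

By Lemma~\ref{lem:automaton}(2), each value of these functions is a sum over boundedly many paths. By Lemma~\ref{lem:automaton}(3), membership in each family is therefore a local relation between a code and a tuple of parameters. So $\F$, $\T$, and $\mathcal L$ are blocky by Theorem~\ref{thm:blocky}. They are $G$-invariant, and their members have bounded diameter.

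Fix coordinates for $\F$. The set $B(w)\cap\Sigma^j(t)\cap I_p$ has bounded size. We may therefore choose $C_1$ so that, for all $p$, the following sets are sources:
\begin{equation}\label{eq:sources}
(E_0\cap B(w)\cap\Sigma^h(t))\setminus I_p\quad\text{and}\quad E_1\setminus I_p,
\end{equation}
where $E_0$ is a coordinate and $E_1$ is a level set of some $A_z(t,\cdot)$.

The key observation is that
\begin{equation}\label{eq:saturation}
\begin{gathered}
\text{the intersection of a tail with a ball $B(w')$ is $\F$-simple}\\
\text{and is covered by boundedly many sets $\Sigma^h(t)$.}
\end{gathered}
\end{equation}
Indeed, the middle state $t$ of a path of length $2h$ from $B(w)$ to $B(w')$ lies in $O_w\cap I_{w'}$, so there are boundedly many choices for it. On $B(w')$, the function $\one_FA_z^{2h}$ is a combination of the corresponding functions $A_z^h(t,\cdot)$.

\emph{Step 2: the family $\Phi$.} Let $\T_p$ consist of the $(\T,C_2)$-simple sets that lie in a tail and in $O_p$, where $C_2$ is large. Take coordinates $\E_p$ for $\T_p$ and $\E$ for $\mathcal L$, and set
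\[
\Phi=\{f_E:E\in\E_p\}\sqcup\{\one_E:E\in\E\}.
\]
Locate each function at a point of $E$. If $f_E(y)\ne0$, then $E$ meets $O_p\cap I_{y^+}$. Lemma~\ref{lem:automaton} and the bounded overlap of coordinates now give (1) and uniform boundedness.

\emph{Step 3: expanding sources.} Let $F$ be a source disjoint from $I_p$. If a path of length $2h$ leads from $t\in F$ to $u$, then $(t|p)_u=d(t,u)-(u|p)_t\ge r$. Hence the tails of $F$ lie in $O_p$. The identity
\[
f_F(y)=\sum_{i<2h}(\one_FA_z^i)(y^+)+\sum_u(\one_FA_z^{2h})(u)f_u(y)
\]
shows that $f_F$ is a bounded combination of nearby members of $\Phi$. Applied to the second kind of source in \eqref{eq:sources}, this proves (2).

\emph{Step 4: expanding subsets of tails.} Let $E$ be a $\T$-simple subset of a tail $Y$ with center $m$. We claim that $f_{E\setminus I_p}$ is a bounded combination of nearby members of $\Phi$. Let $T$ be the union of the balls centered on $[m,p]$. Boundedly many of them meet $Y$. Since $Y\sbs O_m$, we have $Y\cap I_p\sbs T$.

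A state $u\in Y\setminus T$ is reached from some $s\in B(m)$ with $(s|m)_u\ge9\rho$, and it satisfies $(m|p)_u\ge\rho-\delta$. Thus $u\in O_p$. The set $E\setminus T$ is built from boundedly many sets $(Y\cap Y')\setminus T$ with $Y'\in\T$. These belong to $\T_p$ once $C_2$ is large, independently of $E$. This handles $E\setminus T$.

By \eqref{eq:saturation}, $E\cap T$ splits into boundedly many $\F$-simple pieces, each contained in some $B(w)\cap\Sigma^h(t)$. Expand the indicator of a piece in the coordinates of $\F$, and multiply by the indicator of $(B(w)\cap\Sigma^h(t))\setminus I_p$. This expresses $(E\cap T)\setminus I_p$ through sources of the first kind in \eqref{eq:sources}. Step 3 completes the proof of the claim.

\emph{Step 5: proof of (3).} Members of $g\E$ are $\mathcal L$-simple, so they expand in $\E$; for these we set $E_\varphi=\emptyset$. For $\varphi=f_E$ with $E\in g\E_p$, apply Step 4 and set $E_\varphi=E\cap I_p\sbs O_{gp}\cap I_p$. Each ball contains the locations of boundedly many $\varphi$ with $E_\varphi\neq\emptyset$, so these use any member of $\Phi$ boundedly often. For the remaining $\varphi$, reduce the expansions. Those using a given member of $\Phi$ involve only functions located in one ball of bounded radius. By (1), for $\Phi$ and for $g\Phi$, Lemma~\ref{lem:congestion} applies.
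\end{proof}

\subsection{Expansion along a Geodesic}
Put $\eps=|1-z|$, and for small $\eps_0>0$ let
\[
\Omega_1=\{z:\eps<\min(\eps_0,2(1-|z|))\},\qquad\Omega_0=\{z:|z|<1-\eps_0/2\}.
\]
Let $\sigma(0),\dots,\sigma(d)=p$ be a geodesic, and put $\sigma(j)=p$ for $j>d$. A non-terminal state is \emph{at $j$} if $j\le d$ and it lies within $c_1$ of $\sigma(j)$. Here $c_1$ is much larger than $L$ and the distance bound in Lemma~\ref{lem:automaton}(2).

Let $s$ be at $j$, and let $m$ be large. Apply Lemma~\ref{lem:frame}(2) repeatedly, stopping at states within $d-j-m$ of $p$. All states encountered after $s$ lie in $O_s\cap I_p$. We obtain
\begin{equation}\label{eq:push}
f_s=\sum_tH_z(s,t)f_t+(\text{a bounded combination of members of $\Phi$ near $s$}).
\end{equation}
The bounds in the last term depend on $m$. The states $t$ are at $j+m$, and their number is bounded independently of $m$. Since $I_p$ is closed under predecessors, $H_z(s,t)$ is the total weight of all stopped paths from $s$ to $t\in I_p$. For some $C_0$ independent of $m$, we have
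\begin{equation}\label{eq:Hbounds}
\sum_t|H_z(s,t)|\le C_0,\qquad\sum_{t\in\Sigma_2}|H_z(s,t)|\le C_0\theta^m.
\end{equation}
Moreover, if $s\in\Sigma_1$ and $x=\sigma(j)$, there is a $\beta\in[0,1]$ with
\begin{equation}\label{eq:rankone}
\sum_t|H_1(s,t)-\beta H_1(x^-,t)|\le C_0\theta^m.
\end{equation}
To see this, choose $y=\sigma(j+m-C)$ so that no path from $s$ or $x^-$ to $y^+$ is stopped, and put $\beta=W(s,y^+)$. Apply \eqref{eq:switch} to stopped paths, with $s'=x^-$ and $t'=y^+$, and use Lemma~\ref{lem:meeting}.

Put $n=2m$ and $u_i=\psi_z(\sigma(in),\cdot)$. Let $\RR_i$ be the absolutely convex hull of $0$ and the functions $f_s$ with $s$ at some $j\in[in,(i+1)n]$. Let $\QQ_i$ be the absolutely convex hull of the members of $\Phi$ within a large fixed distance of $\sigma(in)$.

\begin{lemma}\label{lem:expansion}
There are $m$ and $\eps_0,c>0$ such that the following holds for $z\in\Omega_1$. Every function in $au_0+b\RR_0$, with $a\in\C$ and $b\geq0$, belongs to $a'\psi_z(p,\cdot)+\sum_{i\le d/n}c_i\QQ_i$, where
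\[
|a'|\le Ce^{-c\eps d}(|a|+b),\qquad c_i\le C2^{-i}b+C\eps e^{-c\eps i}(|a|+b).
\]
For $z\in\Omega_0$ and a possibly different $m$, we have $\RR_0\sbs\sum_iC2^{-i}\QQ_i$.
\end{lemma}

\begin{proof}
Let $z\in\Omega_1$. By \eqref{eq:difference} and \eqref{eq:push},
\begin{equation}\label{eq:vacuum}
\psi_z(\sigma(j),\cdot)-u_{i+1}\in C\eps(\QQ_i+\RR_{i+1})\qquad\text{for }in\le j\le(i+2)n.
\end{equation}
Apply \eqref{eq:push} twice to a generator of $\RR_i$. Before the second application, subtract from each $f_t$ with $t\in\Sigma_1$ the multiple of $\psi_z(x,\cdot)$ given by \eqref{eq:rankone}. By \eqref{eq:Hbounds} and \eqref{eq:rankone}, the coefficients of the remaining functions $f_t$ have absolute sum at most $2C_0^2\theta^m+C\eps$. Fix $m$ with $2C_0^2\theta^m\le1/4$. For small $\eps_0$, \eqref{eq:vacuum} then shows that each member of $\RR_i$ is a bounded multiple of $u_{i+1}$ plus a member of $C\QQ_i+\frac12\RR_{i+1}$.

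Hence a function in $a_iu_i+b_i\RR_i$ lies in
\[
a_{i+1}u_{i+1}+b_{i+1}\RR_{i+1}+C(b_i+\eps|a_i|)\QQ_i,
\]
where $|a_{i+1}-a_i|\le Cb_i$ and $b_{i+1}\le\frac12b_i+C\eps|a_i|$. Iterate from $(a_0,b_0)=(a,b)$ until $in>d$, at which point $u_i=\psi_z(p,\cdot)$ and $\RR_i=\{0\}$.

It remains to show that $a_i$ decays. Let $k=\lceil T/\eps\rceil$, where $T$ is a large constant. The quantity $|a_i|+2Cb_i$ grows by a factor of at most $1+2C^2\eps$ at each step. So for $i\le k$,
\begin{equation}\label{eq:block}
|a_i|\le C_T(|a|+b),\qquad b_i\le2^{-i}b+C_T\eps(|a|+b).
\end{equation}
Suppose that $\sigma$ is long enough to contain $y=\sigma(kn+C')$, with $C'$ a large constant. By Lemma~\ref{lem:frame}(1), the members of $\QQ_0,\dots,\QQ_{k-1}$ vanish at $y$. Also $|u_0(y)|\le1/8$ for large $T$, and $|u_k(y)|\ge1/2$ for small $\eps_0$. Evaluating our expansion at $y$ gives
\[
|a_k|\le\tfrac14|a|+2w(b+b_k),\qquad w=\sup W.
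\]
Together with \eqref{eq:block}, this gives $|a_k|+8wb_k\le\frac12(|a|+8wb)$ for small $\eps_0$. Repeating the argument on successive blocks of $k$ steps, and using \eqref{eq:block} within blocks, proves the first assertion.

For $z\in\Omega_0$, the sum $\sum_t|H_z(s,t)|$ tends to $0$ uniformly as $m\to\infty$. This is because travel in $\Sigma_1$ is damped by $|z|$, and travel in $\Sigma_2$ by Lemma~\ref{lem:automaton}(4). For large $m$ we get $\RR_i\sbs C\QQ_i+\frac12\RR_{i+1}$, as required.
\end{proof}

\subsection{The Representations}
We identify a $G$-invariant function $\psi$ on $G\mu\times G\mu$ with the function $g\mapsto\psi(g,1)$.

\begin{theorem}\label{thm:family}
There is a $c$ such that $\|\psi_z\|_{B_c(G)}\le c$ for all $z\in\Omega_0\cup\Omega_1$.
\end{theorem}

\begin{proof}
Take $p=\mu$, and first let $z\in\Omega_1$. Let $\mathcal H$ be the space of functions
\[
a\psi_z(p,\cdot)+\sqrt\eps\sum_{\varphi\in\Phi}c_\varphi\varphi,\qquad(a,(c_\varphi))\in\C\oplus\ell^2(\Phi),
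\]
with the quotient norm. The sums are pointwise finite by Lemma~\ref{lem:frame}(1). So $\mathcal H$ is a Hilbert space, and evaluation at $p$ has bounded norm.

Let $g\in G$, and let $\sigma$ be a geodesic from $gp$ to $p$. We expand the $g$-translates of the generators of $\mathcal H$. Each member of $\Phi$ occurs in boundedly many $\QQ_i$. Thus Lemma~\ref{lem:expansion}, with $b=0$, gives
\[
\|\psi_z(gp,\cdot)\|_{\mathcal H}^2\le C+C\eps^{-1}\sum_i\eps^2e^{-2c\eps i}\le C.
\]
For the functions $\sqrt\eps\varphi$ with $\varphi\in g\Phi$, use Lemma~\ref{lem:frame}(3). The bounded combinations there form a matrix with bounded row and column sums. The states in the sets $E_\varphi$ lie along $\sigma$, with boundedly many pairs $(\varphi,t)$ at each position $j$. Apply Lemma~\ref{lem:expansion} to each such $f_t$, using the part of $\sigma$ that begins at $j$. The sequence $2^{-i}+\eps e^{-c\eps i}$ has bounded sum, so the resulting coefficients of $\sqrt\eps\Phi$ again form a matrix with bounded row and column sums. The resulting coefficients of $\psi_z(p,\cdot)$ have square sum at most $C\sum_j\eps e^{-2c\eps(d-j)}\le C$.

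By the Schur test, translation by $g$ maps $\mathcal H$ to itself, with norm bounded independently of $g$ and $z$. The number $\psi_z(gp,p)$ is the value at $p$ of the translate of $\psi_z(p,\cdot)$, so $\psi_z$ is a coefficient of bounded norm.

For $z\in\Omega_0$, use the space of functions $\sum c_\varphi\varphi$ with $(c_\varphi)\in\ell^2(\Phi)$, and the last assertion of Lemma~\ref{lem:expansion}. That assertion also bounds the norm of $\psi_z(p,\cdot)=f_{p^-}$.
\end{proof}

Let $P_R$ be the set of pairs $(x,y)\in G\times G$ such that $d_V(x,y)\le R$ for all non-annular $V$.

\begin{corollary}\label{cor:nonannular}
For some $c$, there is a bounded sequence in $B_c(G)$ that tends pointwise to $1$ and consists of local functions, each supported in some $P_R$.
\end{corollary}

\begin{proof}
The map $z\mapsto\psi_z$ is bounded and pointwise holomorphic on the connected open set $\Omega_0\cup\Omega_1$, which contains $[0,1)$. Since balls of $B_c(G)$ are pointwise closed, Cauchy's formula shows that it is holomorphic in norm. By the identity theorem and the Hahn--Banach theorem, each $\psi_z$ lies in the closed span of the Taylor coefficients $A^n(x^-,y^+)$. These are local, and they vanish when $d(x,y)$ is large. Also $\psi_z\to1$ pointwise as $z\to1$. This gives the required sequence, but with support restricted only in the subsurfaces of $\V$. Take the product over the finitely many families $\V$.
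\end{proof}

\section{Dehn Twists and Proper Actions}\label{s:twists}
It remains to make the functions of Corollary~\ref{cor:nonannular} decay in the annular directions, at a cost independent of $R$. We use two measurements of twisting. The first is defined everywhere and is almost additive. The second is defined only on $P_R$, but it can be computed by equality tests.

\subsection{Two Measurements of Twisting}
Let $\Lambda$ be the free abelian group on the set of curves, with the $\ell^1$-norm. Let $\tw_\alpha(x,y)$ be the signed twisting about $\alpha$, given by algebraic intersection numbers of arcs in the annular cover \cite[\S2.4]{MM2}. We choose it integer-valued, antisymmetric, and equivariant. Up to bounded errors, it is additive, has absolute value $d_\alpha$, and increases by $n$ when $y$ is replaced by $T_\alpha^ny$.

\begin{lemma}\label{lem:Q}
There is an equivariant map $Q:G\times G\to\Lambda$ for which $\|Q(x,y)+Q(y,w)-Q(x,w)\|_1$ and $|Q_\alpha-\tw_\alpha|$ are bounded, and such that $Q_\alpha(x,y)\ne0$ implies $d_\alpha(x,y)>M$.
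\end{lemma}

\begin{proof}
Consider one color of annuli. By \cite[\S4]{BBFS}, their mutual projections can be moved equivariantly, by a bounded amount, to sets $\pi'$ with the following property: for some $M'$, the inequality $d'_\alpha(\beta,\gamma)>M'$ implies $\pi'_\beta(\alpha)=\pi'_\beta(\gamma)$. Fix a large $K$. For curves $a,b,\alpha$ of this color with $\alpha\ne a,b$, let $q_\alpha(a,b)$ be the twisting from $\pi'_\alpha(a)$ to $\pi'_\alpha(b)$ if $d'_\alpha(a,b)>K$, and let it be $0$ otherwise.

Let $c$ be a third curve. The defect $q_\alpha(a,b)+q_\alpha(b,c)-q_\alpha(a,c)$ is bounded, and it vanishes if two of the three projections coincide. Consider the curves $\alpha$ with $d'_\alpha(a,b)>K$ and three distinct projections. Any two of them can be named $\alpha,\beta$ so that $\pi'_\beta(\alpha)=\pi'_\beta(a)$ and $\pi'_\alpha(\beta)=\pi'_\alpha(b)$. If $d'_\beta(a,c)>M'$, then $\pi'_\alpha(c)=\pi'_\alpha(\beta)=\pi'_\alpha(b)$, a contradiction. So at most one of these curves has $d'(a,c)>M'$. By symmetry, at most one has $d'(b,c)>M'$, and hence there are at most two. Thus the defect is nonzero for at most six curves $\alpha$.

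Fix a curve $a$ of this color. Put $Q_\alpha(x,y)=q_\alpha(xa,ya)$ for $\alpha\ne xa,ya$. For these two curves, use $\tw_\alpha(x,y)$ if $d_\alpha(x,y)>M$, and $0$ otherwise. Do this for every color.
\end{proof}

From now on, bounds may depend on $R$ unless we say otherwise.

\begin{lemma}\label{lem:t}
There is an equivariant map $t:P_R\to\Lambda$, with $\|t-Q\|_1$ bounded, that has the following property. After boundedly many tests, players holding $x$ and $y$ can each name an element of $\Lambda$ so that the two elements add up to $t(x,y)$.
\end{lemma}

\begin{proof}
A \emph{move} on the orbit $\Mod(S)\mu$ is either right multiplication by one of finitely many generators, or a power of the Dehn twist about a curve of the current tuple. By the distance formula for the pants graph \cite[\S8]{MM2}, pairs in $P_R$ are joined by at most $D=D(R)$ moves.

Write $x\sim_\alpha y$ if $x,y$ are joined by at most $D$ moves, none of them a twist move about $\alpha$. This is a local relation in $(\alpha,x,y)$. Indeed, the two ends of a twist move can be far apart only in the annulus of the twisting curve, and rotations in that annulus preserve the move.

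Call $n$ \emph{valid} if $x\sim_\alpha T_\alpha^{-n}y$. Deleting the twist moves about $\alpha$ from a sequence of moves shows that a valid $n$ exists. By (P1), every valid $n$ is within a bounded distance of $\tw_\alpha(x,y)$. Fix a large $K$. Put $t_\alpha(x,y)=0$ if some valid $n$ has $|n|\le K$, and otherwise let $t_\alpha(x,y)$ be the least valid $n$. By (P3) and (P4), both $t(x,y)$ and $Q(x,y)$ have boundedly many nonzero coordinates. So $\|t-Q\|_1$ is bounded.

The first player lists the $\alpha$ with $d_\alpha(x,\mu)>M$ and $d_V(x,\alpha)\le R+M$ for all $V\supsetneq\alpha$. The second player does the same with $y$. The lists are bounded by (P4). By (P3), their union contains every $\alpha$ with $t_\alpha\neq0$. The players test which entries coincide. For each entry $\alpha$, let $n_1=\tw_\alpha(x,\mu)$ if $\alpha$ is on the first list, and $n_1=0$ otherwise. Define $n_2$ in the same way from $\tw_\alpha(\mu,y)$ and the second list. If $t_\alpha\ne0$, then $t_\alpha-n_1-n_2$ is bounded.

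Theorem~\ref{thm:blocky}, applied to inputs that the players have twisted about $\alpha$, lets them decide the validity of each $n$ with $|n|\le K$ and of each $n$ near $n_1+n_2$. They thereby learn either that $t_\alpha=0$ or the value of $t_\alpha-n_1-n_2$. This suffices.
\end{proof}

\subsection{The Perturbation}
Let $\mathsf H$ be the $L^2$-space of independent uniform variables $\vartheta_\alpha\in[-\eps,\eps]$, one for each curve. The group $\Lambda\rtimes G$ has a unitary representation $\tau$ on $\mathsf H$, in which $\lambda$ multiplies by $e^{i\langle\vartheta,\lambda\rangle}$ and $G$ permutes the variables. Note that $\|\tau(\lambda)-I\|\le\eps\|\lambda\|_1$.

\begin{lemma}\label{lem:perturb}
Let $c\ge3$, and let $\psi\in B_c(G)$ be local and supported in $P_R$. Define
\[
k_\eps(g)=\psi(g,1)\langle\tau(t(g,1))\one,\one\rangle=\psi(g,1)\prod_\alpha\frac{\sin(\eps t_\alpha(g,1))}{\eps t_\alpha(g,1)}.
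\]
Then $\|k_\eps\|_{B_c}\le\|\psi\|_{B_c}+O(\eps)$ as $\eps\to0$.
\end{lemma}

\begin{proof}
Bounds in this proof may depend on $\psi$. The group $\Lambda\rtimes G$ acts on $Y=G\times\Lambda$. We measure nearness in $Y$ by the invariant function
\[
\rho((y,\lambda),(y',\lambda'))=\|\lambda+Q(y,y')-\lambda'\|_1,
\]
which is symmetric and satisfies the triangle inequality up to an additive constant.

\emph{Step 1: an invariant filtration.} Let $\K_0$ consist of the nonempty sets
\[
\{(y,\lambda+t(x,y)):\psi(x,y)=a\},\qquad x\in G,\ \lambda\in\Lambda,\ a\ne0.
\]
They have bounded diameter. They form a blocky family, by Theorem~\ref{thm:blocky} and Lemma~\ref{lem:t}. Indeed, to decide whether $(y,\lambda')$ belongs to such a set, the players compute $\psi(x,y)$, write $t(x,y)=\lambda_1+\lambda_2$, and test whether $\lambda+\lambda_1=\lambda'-\lambda_2$. The resulting functions $v_c$ of \S\ref{s:coordinates} are permuted by $\Lambda$. Let $r$ be as in that section, and let $n$ be large compared with $r$.

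Let $\K_{j+1}$ consist of the nonempty sets $F$ for which there are $n$ distinct $F_i\in\K_j$ such that each point lies in at most $r$ of the sets $F_i\triangle F$. These families are $\Lambda\rtimes G$-invariant. Any two points of $F$ lie in a common $F_i$, so all members have bounded diameter. In particular, $\Lambda$ acts freely on them.

By induction, the indicator of each member of $\K_j$ is a sum of at most $r-j$ functions $v_c$. For the inductive step, find a sunflower of size $2r+1$ among index sets representing the $F_i$. Its kernel is smaller, and it represents $F$ by \eqref{eq:majority}. Thus $\K_r$ is empty. Let $\K$ be the formal disjoint union of the $\K_j$.

\emph{Step 2: triangular matrices.} We make all choices $\Lambda$-equivariantly. Apply Lemma~\ref{lem:mobius} to index sets representing $\K_j$, with $N=nr$. By \eqref{eq:majority}, we obtain functions $e_F$, $F\in\K_j$, of bounded overlap, such that $e_F-\one_F$ is a bounded combination of indicators from $\K_{j+1}$. Discard the terms that are not linked to $F$ by a chain of intersecting terms. This only restricts $e_F$ to a subset, and the remaining terms are near $F$. By downward induction, $\one_F-e_F$ is a bounded combination of functions $e_{F'}$, with $F'$ near $F$ and of higher level.

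For $g\in G$, it follows that $ge_F-e_{gF}$ is a bounded combination of functions $e_{F'}$, with $F'$ near $gF$ and of higher level. These differences have bounded overlap. After reducing the combinations, Lemma~\ref{lem:congestion} shows that each $F'$ is used for boundedly many $F$.

Choose a set $\K^0$ of representatives of the $\Lambda$-orbits in $\K$, all near $(1,0)$. For $F\in\K^0$, write the expansion just obtained as
\[
ge_F=\sum_{F'\in\K^0,\ \lambda\in\Lambda}m_g(F',F,\lambda)\,\lambda e_{F'}.
\]
Since $gF$ is near $(g,0)$ and $\lambda F'$ is near $(1,\lambda)$, only elements $\lambda$ with $\|\lambda-Q(g,1)\|_1$ bounded occur. Define matrices indexed by $\K^0$ by
\[
T(g)_{F',F}=\sum_\lambda m_g(F',F,\lambda)\tau(\lambda)\tau(g),\qquad T_0(g)_{F',F}=\sum_\lambda m_g(F',F,\lambda).
\]
Put $U(g)=\tau(Q(g,1))\tau(g)$ and $T'(g)=T_0(g)\otimes U(g)$. By the Schur test, $T(g)$ and $T'(g)$ are bounded operators on $\ell^2(\K^0;\mathsf H)$. Each is the sum of a level-preserving unitary and an operator of bounded norm that strictly raises the level. Rescaling the norms on the finitely many levels, we arrange that
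\begin{equation}\label{eq:close}
\|T(g)\|\le2,\qquad\|T'(g)\|\le2,\qquad\|T(g)-T'(g)\|\le\eta:=C\eps
\end{equation}
for all $g$. The bound $2$ does not depend on $R$ or $\psi$.

\emph{Step 3: the coefficient.} Let $\Psi(y,\lambda)=\psi(1,y)\one[\lambda=t(1,y)]$. This is a finite combination of functions $\lambda e_F$ with $F\in\K^0$. Replace each of them by $\delta_F\otimes\tau(\lambda)\one$ to obtain a vector $v$. Define a functional $w$ by
\[
w(\delta_F\otimes\zeta)=\sum_\lambda e_F(1,\lambda)\langle\tau(\lambda)\zeta,\one\rangle.
\]
By bounded overlap at $(1,0)$, only finitely many pairs $(F,\lambda)$ contribute to $w$. Let $g=g_1\cdots g_d$. Expanding $g\Psi$ one factor at a time and evaluating on $\{1\}\times\Lambda$ gives
\[
k_\eps(g)=w(T(g_1)\cdots T(g_d)v).
\]
Let $v',w'$ be obtained from $v,w$ by replacing each $\tau(\lambda)$ with $I$. They are within $O(\eps)$ of $v,w$. The same computation, with the trivial representation in place of $\tau$, shows that
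\begin{equation}\label{eq:mainterm}
w'(T'(g_1)\cdots T'(g_d)v')=\psi(g,1)\langle U(g_1)\cdots U(g_d)\one,\one\rangle.
\end{equation}

If $\psi$ is a coefficient of $\pi$, then the right side of \eqref{eq:mainterm} is the corresponding coefficient of the product of the operators $\pi(g_i)\otimes U(g_i)$, which have norm at most $c$. Next, the operators
\[
\begin{pmatrix}T(g)&\eta^{-1}(T(g)-T'(g))\\0&T'(g)\end{pmatrix}
\]
have norm at most $3$, by \eqref{eq:close}. The upper right entry of their product is
\[
\eta^{-1}\bigl(T(g_1)\cdots T(g_d)-T'(g_1)\cdots T'(g_d)\bigr).
\]
So the difference between $k_\eps(g)$ and \eqref{eq:mainterm} is a sum of three coefficients of products of operators of norm at most $3$. In each of them, the two vectors are independent of $d$ and the product of their norms is $O(\eps)$. Apply Lemma~\ref{lem:multilinear} to the direct sum of these families of operators.
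\end{proof}

We can now prove Theorems~\ref{thm:B} and~\ref{thm:A}.

\begin{theorem}\label{thm:coefficients}
For some $c$, there is a bounded sequence in $B_c(G)$ that consists of functions vanishing at infinity and tends pointwise to $1$.
\end{theorem}

\begin{proof}
Let $\psi$ be a term of the sequence in Corollary~\ref{cor:nonannular}, where we may take $c\geq3$. If $g\to\infty$ with $(g,1)\in P_R$, then $\sup_\alpha|t_\alpha(g,1)|\to\infty$ by (P5). So $k_\eps$ vanishes at infinity. As $\eps\to0$, it tends pointwise to $\psi$, and by Lemma~\ref{lem:perturb} its norm is eventually at most $\|\psi\|_{B_c}+1$. Take a diagonal sequence.
\end{proof}

\begin{theorem}\label{thm:main}
The group $\Mod(S)$ has a proper, uniformly Lipschitz affine action on a Hilbert space. This action is isometric for an equivalent norm that is uniformly convex and uniformly smooth.
\end{theorem}

\begin{proof}
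By Theorem~\ref{thm:coefficients} and Lemma~\ref{lem:proper}, $G$ has such an affine action on a Hilbert space $H$. The $G$-equivariant maps $\Mod(S)\to H$ form an affine space isomorphic to $H^{[\Mod(S):G]}$. Right translation gives a uniformly Lipschitz affine action of $\Mod(S)$ on this space. Evaluation at the identity shows that its restriction to $G$ is proper, and hence so is the whole action. The last assertion follows from \cite[Proposition~2.3]{BFGM}, by which a uniformly bounded group of operators on a superreflexive space preserves an equivalent uniformly convex and uniformly smooth norm.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BFGM} U. Bader, A. Furman, T. Gelander, N. Monod, \emph{Property (T) and rigidity for actions on Banach spaces}, Acta Math. 198 (2007).
\bibitem{Beh} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).
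\bibitem{BHS1} J. Behrstock, M. Hagen, A. Sisto, \emph{Asymptotic dimension and small-cancellation for hierarchically hyperbolic spaces and groups}, Proc. Lond. Math. Soc. 114 (2017).
\bibitem{BHS2} J. Behrstock, M. Hagen, A. Sisto, \emph{Hierarchically hyperbolic spaces II}, Pacific J. Math. 299 (2019).
\bibitem{BHS3} J. Behrstock, M. Hagen, A. Sisto, \emph{Quasiflats in hierarchically hyperbolic spaces}, Duke Math. J. 170 (2021).
\bibitem{BM} J. Behrstock, Y. Minsky, \emph{Dimension and rank for mapping class groups}, Ann. of Math. 167 (2008).
\bibitem{BF} G. Bell, K. Fujiwara, \emph{The asymptotic dimension of a curve graph is finite}, J. Lond. Math. Soc. 77 (2008).
\bibitem{BBF} M. Bestvina, K. Bromberg, K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).
\bibitem{BBFS} M. Bestvina, K. Bromberg, K. Fujiwara, A. Sisto, \emph{Acylindrical actions on projection complexes}, Enseign. Math. 65 (2019).
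\bibitem{Bow} B. Bowditch, \emph{Tight geodesics in the curve complex}, Invent. Math. 171 (2008).
\bibitem{DKN} V. Disarlo, T. Koberda, J. de la Nuez Gonz\'alez, \emph{The model theory of the curve graph}, arXiv:2008.10490.
\bibitem{DM} C. Dru\c{t}u, J. Mackay, \emph{Actions of acylindrically hyperbolic groups on $\ell^1$}, arXiv:2309.12915.
\bibitem{ER} P. Erd\H{o}s, R. Rado, \emph{Intersection theorems for systems of sets}, J. London Math. Soc. 35 (1960).
\bibitem{Gar} C. Gartland, \emph{Hyperbolic metric spaces and stochastic embeddings}, arXiv preprint (2024).
\bibitem{GVZ} C. Gartland, I. Vergara, T. Zheng, \emph{$L_1$ actions and embeddings of Property A spaces}, arXiv:2606.17346.
\bibitem{GZ} C. Gartland, T. Zheng, \emph{Uniformly Lipschitz hyperbolic group actions on $\ell^p$}, arXiv:2609.30583.
\bibitem{HHH} L. Hambardzumyan, H. Hatami, P. Hatami, \emph{Dimension-free bounds and structural results in communication complexity}, Israel J. Math. 253 (2023).
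\bibitem{dLdlS} T. de Laat, M. de la Salle, \emph{Actions of higher rank groups on uniformly convex Banach spaces}, arXiv preprint (2023).
\bibitem{Laf} V. Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. 143 (2008).
\bibitem{Laj} H. Lajoinie-Dodel, \emph{Strong Property (T) and relatively hyperbolic groups}, arXiv:2312.14296.
\bibitem{Lin} B. Lindstr\"om, \emph{On the vector representations of induced matroids}, Bull. London Math. Soc. 5 (1973).
\bibitem{MM1} H. Masur, Y. Minsky, \emph{Geometry of the complex of curves I}, Invent. Math. 138 (1999).
\bibitem{MM2} H. Masur, Y. Minsky, \emph{Geometry of the complex of curves II}, Geom. Funct. Anal. 10 (2000).
\bibitem{Min} I. Mineyev, \emph{Straightening and bounded cohomology of hyperbolic groups}, Geom. Funct. Anal. 11 (2001).
\bibitem{Nis} S. Nishikawa, \emph{$\mathrm{Sp}(n,1)$ admits a proper 1-cocycle for a uniformly bounded representation}, arXiv:2003.03769.
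\bibitem{Opp} I. Oppenheim, \emph{Banach property (T) for $\mathrm{SL}_n(\Z)$ and its applications}, Invent. Math. 234 (2023).
\bibitem{Oza} N. Ozawa, \emph{Weak amenability of hyperbolic groups}, Groups Geom. Dyn. 2 (2008).
\bibitem{Pis} G. Pisier, \emph{Are unitarizable groups amenable?}, Progr. Math. 248, Birkh\"auser (2005).
\bibitem{PS} T. Pytlik, R. Szwarc, \emph{An analytic family of uniformly bounded representations of free groups}, Acta Math. 157 (1986).
\bibitem{Ver} I. Vergara, \emph{Property (T) for uniformly bounded representations and weak*-continuity of invariant means}, arXiv:2212.13275.
\bibitem{Web} R. Webb, \emph{Combinatorics of tight geodesics and stable lengths}, Trans. Amer. Math. Soc. 367 (2015).
\end{thebibliography}

\end{document}
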